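\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vl}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{definition}{Definition}[subsection]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\textbf{\LARGE Exponentially Long Lifetime and Euler Dynamics\\[2mm]
for the Hot, Magnetized Vlasov Poisson System}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We study a finite cloud of collisionless plasma in $\R^3$, placed in a strong uniform magnetic field of size $\eps^{-1}$. The interaction is electrostatic and there may be several species. The data are ill-prepared and of Gevrey class, and their amplitude $\delta$ is small but may be independent of $\eps$. The usual estimates for strongly magnetized plasmas are uniform in $\eps$ on time intervals of size one. We prove dispersive estimates that are uniform up to the time $\exp(S/\eps\delta)$, for every $S>0$, and we identify the dynamics on this scale. The cloud stretches into a column along the field, and each cross section of the column solves the \emph{two dimensional incompressible Euler equation} in the time variable $s=\eps\delta\log t$. As a consequence, the time needed to leave a flux tube is at least $\exp(c/\eps\delta)$, and for some neutral clouds it is at most $\exp(C/\eps\delta)$. The proof combines a foliation of phase space by sheets that are cold along the field, an exact removal of the fast gyration, and a tame Gevrey energy inequality.
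\end{abstract}

{\small\textbf{\textit{Keywords---}} Vlasov Poisson, Strong Magnetic Field, Long Time Behavior, Euler Equation, Plasma Physics}

\tableofcontents

\section{Introduction and Main Result}

The subject of this article is the long time behavior of the Magnetized Vlasov Poisson (MVP) system
\begin{align}
&\partial_tf_a+v\cdot\nabla_xf_a+w\,\partial_zf_a+q_a\big(\delta E_\perp+\eps^{-1}Jv\big)\cdot\nabla_vf_a+q_a\delta E_\parallel\,\partial_wf_a=0,\label{vlasov}\\
&(E_\perp,E_\parallel)=\nabla_{x,z}\Delta_{x,z}^{-1}\rho,\qquad \rho:=\sum_ae_a\int f_a\,dv\,dw .\label{poisson}
\end{align}
It is convenient to prescribe the data at time one,
\begin{equation}\label{data}
f_a|_{t=1}=f_a^{in}(x,z,v,w).
\end{equation}
The position is $(x,z)\in\R^2\times\R$ and the velocity is $(v,w)\in\R^2\times\R$. The external magnetic field has size $\eps^{-1}$ and points along the $z$-axis, so that $J(v_1,v_2):=(v_2,-v_1)$. The index $a$ runs over finitely many species, with charges $e_a$ and charge to mass ratios $q_a\neq0$. The parameter $\delta$ is the amplitude of the plasma density. Throughout, $\eps,\delta\in(0,1]$.

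A basic question about magnetized plasmas is how long the external field keeps the particles confined once their own field is taken into account. For the relativistic Vlasov Maxwell system, Cheverry and Ibrahim \cite{cold} obtained estimates uniform in $\eps$ for cold plasmas. Cheverry, Ibrahim and Preissl \cite{hot} treated hot and dilute plasmas, with uniformly bounded fields when the data are prepared. They asked whether preparation and diluteness can be removed. A uniform lifespan for dense plasmas was then found in \cite{dense}. All these results concern a time interval of size one. For a fixed field, existence is much better understood. Global solutions of the MVP system with one species are constructed in \cite{rege}, and global regularity for the one-species relativistic Vlasov Maxwell system is the subject of the preprint \cite{openai}. Such existence theorems do not tell where the plasma goes.

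The limit $\eps\to0$ has also been studied extensively in the electrostatic case. In three dimensions and on bounded time intervals, the particles stay on their initial field lines \cite{FS,GSR}. Drift corrections are justified in \cite{FR} for given or smoothed fields. The Euler equation is known to appear on the time scale $\eps^{-1}$ for plasmas that are two dimensional from the outset \cite{GSR,brenier,SR}. A finite three dimensional cloud behaves differently, because it spreads along the field lines and its density tends to zero.

Without magnetic field, small solutions disperse \cite{BD,GS} and satisfy modified scattering \cite{IPWW}. We know of no counterpart of this theory in a uniform magnetic field. The closest results we are aware of concern the linearized system on the torus \cite{BW}, and the unmagnetized screened equation on the line, whose density decays at the same slow rate as ours \cite{IRW,wei}.

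Our first result takes the uniform estimates from times of size one to exponentially long times. The only assumption on $f^{in}$ is the Gevrey condition \eqref{gevrey} below.

\begin{theorem}\label{thm1}
[Uniform estimates over exponentially long times, for ill-prepared data]
Let $f^{in}$ satisfy \eqref{gevrey}. There is $\delta_0>0$ with the following property. For every $S>0$ there is $\eps_0\in(0,1]$ such that, for $\delta\le\delta_0$ and $\eps\le\eps_0$, the problem \eqref{vlasov}--\eqref{data} has a unique smooth, compactly supported solution on the interval
\begin{equation}\label{interval}
1\le t\le \exp\Big(\frac{S}{\eps\delta}\Big).
\end{equation}
On this interval, for all $\alpha$ and $i$,
\begin{align}
&\supp f_a(t)\subset\big\{|x|+|v|+|w|+|z|/t\le C\big\},\label{support}\\
&\big\|\partial_x^\alpha(t\partial_z)^i(\rho,E_\perp)(t)\big\|_{L^\infty}\le\frac Ct,\qquad
\big\|\partial_x^\alpha(t\partial_z)^iE_\parallel(t)\big\|_{L^\infty}\le\frac{C\log(2t)}{t^2}.\label{decay}
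\end{align}
The constants $C$ do not depend on $\eps$, $\delta$ or $t$. When $S$ is small enough, one may take $\eps_0=1$.
\end{theorem}

The time scale in \eqref{interval} is the one on which the plasma moves across the field lines. This motion is described by a family of Euler equations in the plane, indexed by the parameter $w\in\R$:
\begin{equation}\label{euler}
\partial_s\omega+\big(J\nabla_x\Delta_x^{-1}\omega\big)\cdot\nabla_x\omega=0,\qquad\omega=\omega(s,x,w).
\end{equation}
To describe its initial value, we also need the guiding center system
\begin{equation}\label{gc}
\partial_tF_a+w\,\partial_zF_a+q_a\delta\,(\partial_z\Delta_{x,z}^{-1}\rho^0)\,\partial_wF_a=0,\qquad\rho^0:=\sum_ae_a\int F_a\,dw,\qquad F_a|_{t=1}=\int f^{in}_a\,dv .
\end{equation}

\begin{theorem}\label{thm2}
[Euler dynamics in logarithmic time]
In the setting of Theorem \ref{thm1}, there is a smooth global solution $\omega=\omega^{\eps,\delta}$ of \eqref{euler} such that, for every $r$ and every $t$ as in \eqref{interval},
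\begin{equation}\label{mainapprox}
\big\|\,t\rho(t,x,tw)-\omega(\eps\delta\log t,x,w)\big\|_{H^r(\R^3_{x,w})}\le C\Big(\eps+\frac{\log^2(2t)}{t}\Big).
\end{equation}
Its initial value satisfies
\begin{equation}\label{omega0}
\|\omega(0)-\omega^{in}\|_{H^r}\le C(\eps+\delta),\qquad\omega^{in}(x,w):=\sum_ae_a\int f^{in}_a\,dz\,dv .
\end{equation}
For fixed $\delta$, the function $\omega^{\eps,\delta}(0)$ converges in every $H^r$, as $\eps\to0$, to the profile $\lim_{t\to\infty}t\rho^0(t,x,tw)$ of \eqref{gc}.
\end{theorem}

These two results determine the order of magnitude of the logarithm of the confinement time. Let $R$ be larger than the maximum of $|x|$ on $\supp f^{in}$. Denote by $T_R$ the supremum of the times up to which the smooth solution exists and is supported in the flux tube $\{|x|<R\}$.

\begin{corollary}\label{cor}
[The confinement time is exponential]
Let $\eps$ be small enough, with either $\delta\le\delta_0$ fixed or $\delta=\eps$.
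\begin{itemize}
\item[(i)] For all data as above, $T_R\ge\exp(c/\eps\delta)$ for some $c>0$.
\item[(ii)] Take two species, with $e_1=-e_2>0$ and $q_1=-q_2$. Suppose that $f_1^{in}\ge0$ is nonzero and supported in $\{x_2>0\}$, and that $f_2^{in}$ is its mirror image under $x_2\mapsto-x_2$. Then $T_R\le\exp(C/\eps\delta)$ for some $C>0$.
\end{itemize}
\end{corollary}

The rest of the text is organized as follows.

Section \ref{modeling} describes the regime, states the limits of our results, and explains the strategy. In Section \ref{representation}, the MVP system is rewritten in coordinates in which all the remaining motion is slow. Section \ref{proofs} contains the energy inequality, the comparison with the Euler equation, and the proofs of the three statements above. The Fourier estimates used along the way are proved in the Appendix.

\section{Modeling of Magnetized Plasma}\label{modeling}

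\subsection{Assumptions and Framework}

The physical distributions are $\delta f_a$, and the physical electric field is $\delta(E_\perp,E_\parallel)$. The hypotheses have the following meaning.

\smallskip
\textsc{\textbf{Hot:}} The velocities are of size one. Smallness of $\delta$ says that the potential energy of the cloud is small compared with its kinetic energy.

\smallskip
\textsc{\textbf{Dense or Dilute:}} In the terminology of \cite{hot}, the plasma is dilute when $\delta=\eps$, and dense when $\delta$ does not depend on $\eps$. Both cases are covered. In the dilute case, \eqref{interval} reads $t\le\exp(S/\eps^2)$.

\smallskip
\textsc{\textbf{Ill-Prepared:}} Nothing is assumed about $Jv\cdot\nabla_vf^{in}$, so $\partial_tf$ is in general of size $\eps^{-1}$. Neutrality is allowed but not required.

\smallskip
\textsc{\textbf{Conditions on the Initial Data:}} Each $f_a^{in}$ is compactly supported in $\R^6$, and there are $\gamma\in(1,2)$ and $C>0$ such that
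\begin{equation}\label{gevrey}
\|\partial^\alpha f^{in}_a\|_{L^\infty}\le C^{|\alpha|+1}(\alpha!)^\gamma\quad\text{for all }\alpha .
\end{equation}
We write $G^\gamma$ for this Gevrey class and use its standard properties \cite[Chapter 1]{rodino}. It contains cutoff functions. It is stable under products and compositions, with uniform bounds. A compactly supported $g\in G^\gamma$ satisfies $|\hat g(\Xi)|\le C\exp(-c|\Xi|^{1/\gamma})$.

We fix an exponent $\sigma$ and introduce three abbreviations:
\begin{equation}\label{notation}
\frac12<\sigma<\frac1\gamma,\qquad\kappa:=\eps\delta,\qquad\mu(t):=\sqrt\delta\;t^{-\frac12-\sigma},\qquad h(t):=\frac{\log^2(2t)}{t}.
\end{equation}
Note that $t\mu\le1$ and $\int_1^\infty\mu\,dt=\sqrt\delta/(\sigma-\frac12)$. The symbol $\lesssim$ never hides a dependence on $\eps$, $\delta$ or $t$.

\subsection{Comments on Theorems \ref{thm1} and \ref{thm2} and Strategy of the Proof}

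In the dilute regime, \eqref{omega0} allows any compactly supported $G^\gamma$ function as limiting initial vorticity. The corresponding Euler flow is then reproduced by a plasma cloud for as long as one wishes in the variable $s$. Since \eqref{euler} conserves the $L^\infty$ norm, the rate $1/t$ for $\rho$ in \eqref{decay} cannot be improved.

Our model is simpler than that of \cite{hot} in several respects. It is electrostatic and non-relativistic, the external field is uniform, and there is no homogeneous background. We also require Gevrey data, and we do not reach $t=\infty$ at fixed $\eps$. We do not claim that $\gamma<2$ is optimal. The corresponding statements for the Vlasov Maxwell system remain open.

\smallskip
There are three obstructions to uniform estimates. The following description of them is informal and is not used in the proofs.

The first is the slow decay of the density. It is of size $\delta/t$, so the plasma frequency is $\sqrt{\delta/t}$, and the only general bound for short wave perturbations is $\exp(C\sqrt{\delta t})$. In the equations this appears as a loss of derivatives along the field. The same loss leads to the Gevrey exponent $2$ in \cite{wei}. In addition, particles depart from free streaming by a distance of order $\log^2t$, which would ruin the regularity of the usual profile. We therefore decompose the distribution into sheets that are cold along the field, in the spirit of the multi-fluid formulation of Grenier \cite{grenier}. The departure from free streaming becomes an unknown $p$, which carries its own time weight and $1-\sigma$ extra derivatives.

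The second is that the transverse force, of size $\delta/t$, is not integrable. Treated directly, it would limit the time to $\exp(c/\delta)$. We gain the factor $\eps$ by subtracting the electric drift from the velocity at fixed position. This does not alter the charge density, and it leaves the relation between position, guiding center and gyration velocity \emph{linear}. For this reason no radius of regularity is lost when passing from particles to fields and back.

The third is that, for large $S$, the transverse dynamics is no longer a perturbation. We prove an energy inequality that is tame, in the manner of \cite{LO,KV}. The low norms on which it depends are then controlled by the global regularity of \eqref{euler}.

\section{Representation of the Solutions}\label{representation}

\subsection{The Fields in Self-Similar Variables}

Put $Z=z/t$ and $\varrho(t,x,Z):=t\rho(t,x,tZ)$, and let $(k,\xi)\in\R^2\times\R$ be dual to $(x,Z)$. Then \eqref{poisson} becomes
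\begin{equation}\label{fields}
tE_\perp(t,x,tZ)=K_t\varrho=:\cE,\qquad tE_\parallel(t,x,tZ)=L_t\varrho,
\end{equation}
where $K_t$ and $L_t$ are the Fourier multipliers with symbols
\[
\frac{-ik}{|k|^2+\xi^2/t^2}\qquad\text{and}\qquad\frac{-i\xi/t}{|k|^2+\xi^2/t^2}.
\]
We write $\dot K_t=\partial_tK_t$ and $K=\nabla_x\Delta_x^{-1}$. The field $\cE$ is a gradient in $x$, so $\dv_x(J\cE)=0$.

\begin{definition}
A multiplier $T(k,\xi)$ has \emph{order} $\beta\ge0$ and \emph{size} $C_T$ if
\[
|T(k,\xi)|\le C_T\vl{k,\xi}^\beta\quad\text{for }|k|\ge1,\qquad\int_{|k|\le1}|T(k,\xi)|\,dk\le C_T\vl\xi^\beta .
\]
\end{definition}

If $g$ stays in a bounded subset of $C_c^\infty(\R^3)$, then $\hat g$ decays rapidly. Hence $Tg$ and each of its derivatives are bounded in $L^\infty$ by a multiple of $C_T$.

\begin{lemma}\label{symbols}
The following hold for $t\ge1$.
\begin{itemize}
\item[(a)] $K_t$, $t\dot K_t$, $\nabla_xK_t$ and $t^{-1}\partial_ZK_t$ have order $0$ and size $\lesssim1$.
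\item[(b)] $K_t-K$ has order $1$ and size $\lesssim1/t$.
\item[(c)] $L_t$ has order $2\sigma-1$ and size $\lesssim t^{1-2\sigma}$. It also has order $1$ and size $\lesssim\log(2t)/t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta=|\xi|/t$. The symbols in (a) are bounded by $2(1+|k|^{-1})$. The symbol in (b) has modulus $|k|^{-1}\eta^2/(|k|^2+\eta^2)$. This is at most $\eta$ when $|k|\ge1$, and its integral over $k\in\R^2$ is $\pi^2\eta$.

For (c), we have $|L_t|\le\min(\eta,1)$ when $|k|\ge1$, and
\[
\int_{|k|\le1}|L_t|\,dk=\pi\eta\log(1+\eta^{-2}).
\]
Both quantities are $\lesssim\eta^{2\sigma-1}$, because $0<2\sigma-1<1$. Both are also $\lesssim\vl\xi\log(2t)/t$, because $\log(1+\eta^{-2})\le\log(1+t^2)+\log(1+\xi^{-2})$.
\end{proof}

\subsection{Straightening of the Characteristics}

Let $O=O_a(t):=\exp(q_a(t-1)J/\eps)$ be the cyclotron rotation. It commutes with $J$, and $J^2=-1$. We often omit the index $a$. The new phase space variable is
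\[
X=(Y,u,W,\theta)\in\R^2\times\R^2\times\R\times\R .
\]
Here $Y$ is the guiding center, $u$ is the gyration velocity in the rotating frame, and $W$ replaces the parallel velocity. The variable $\theta$ labels the sheets. The unknowns are a density $n=(n_a)$ and a scalar $p=(p_a)$, both functions of $(t,X)$. The point $X$ represents the particle with
\begin{equation}\label{dictionary}
x=Y-\eps JOu,\qquad Z=W+\frac\theta t,\qquad v=qOu+\frac\kappa tJ\cE(t,x,Z),\qquad w=W-t\mu\,p(t,X).
\end{equation}
At time one we take $p=0$, so that $W=w$ and $\theta=z-w$. We set
\begin{equation}\label{nin}
n_a(1,X):=q_a^2\,f_a^{in}(x,Z,v,w),
\end{equation}
where $\cE(1)$ is the field generated by $f^{in}$. The factor $q_a^2$ is the Jacobian of \eqref{dictionary}. The field $\cE(1)$ belongs to $G^\gamma$, because $\nabla\Delta^{-1}$ commutes with derivatives and maps $L^1\cap L^\infty$ to $L^\infty$. Thus $n(1)$ is bounded in $G^\gamma$ and supported in a fixed ball $B_{R_0}$, uniformly in $\eps$ and $\delta$.

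Let $\chi\in G^\gamma$ be a compactly supported cutoff on $\R^6$. The \emph{moment} of $g=(g_a)$ and the \emph{lift} of $\varphi(x,Z)$ are defined by
\begin{align*}
(\cM g)(x,Z)&:=\sum_ae_a\int(\chi g_a)\big(x+\eps JO_au,\,u,\,Z-\theta/t,\,\theta\big)\,du\,d\theta,\\
\varphi^\sharp_a(X)&:=\chi(X)\,\varphi\big(Y-\eps JO_au,\,W+\theta/t\big).
\end{align*}
Given $(n,p)$, we put $\cE:=K_t\cM n$ and
\begin{equation}\label{vzeta}
v:=qO\,\chi u+\frac\kappa tJ\cE^\sharp,\qquad\zeta:=\frac{\chi\theta}{t}+t\mu\,p,\qquad\cD:=\frac1q\big(O\nabla_u-\eps J\nabla_Y\big).
\end{equation}
The following quantity will turn out to be $t$ times the derivative of $\cE/t$ along the trajectories:
\begin{equation}\label{G}
\begin{aligned}
G:={}&\Big[\big(\dot K_t-t^{-1}K_t\big)\cM n-K_t\dv_x\cM(vn)+t^{-1}\partial_ZK_t\,\cM(\zeta n)\Big]^\sharp\\
&+\sum_{i=1}^2v_i\,(\partial_{x_i}\cE)^\sharp-\zeta\,(t^{-1}\partial_Z\cE)^\sharp .
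\end{aligned}
\end{equation}
Finally, with $e_W$ the unit vector in the direction $W$, we define
\begin{align}
U&:=\Big(J\cE^\sharp+\frac\eps qG,\ -\frac1qO^{-1}JG,\ 0,\ 0\Big),\qquad V:=\frac\kappa t\,U-\mu\,\chi p\,e_W,\label{V}\\
Q&:=-\chi\,\partial_Wp+\kappa\,(t^{-1}J\partial_Z\cE)^\sharp\cdot\cD p .\label{Q}
\end{align}
The straightened system is
\begin{equation}\label{sheet}
\left\{\begin{aligned}
&\partial_tn+V\cdot\nabla_Xn+\mu\,nQ=0,\\
&\partial_tp+V\cdot\nabla_Xp+\Big(\frac32-\sigma\Big)\frac pt=-q\sqrt\delta\;t^{\sigma-\frac32}\,(L_t\cM n)^\sharp .
\end{aligned}\right.
\end{equation}
It contains no negative power of $\eps$, apart from the phase of the rotations $O_a$. In terms of $y:=t^2\mu\,p$, the second equation reads
\begin{equation}\label{yeq}
\partial_ty+V\cdot\nabla_Xy=-q\delta\,(L_t\cM n)^\sharp .
\end{equation}

\begin{proposition}\label{equivalence}
[Return to the MVP system]
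Let $(n,p)$ be a smooth solution of \eqref{sheet} with the above data. Suppose that $n(t)$ stays supported in a ball on which $\chi=1$. Then the images of the measures $n_a\,dX$ under \eqref{dictionary}, with $z=tZ$, have smooth densities $f_a$ that solve \eqref{vlasov}--\eqref{data}. Moreover $\varrho=\cM n$. The same holds if $\chi$ is replaced at some time by another cutoff with the same property.
\end{proposition}

\begin{proof}
All computations take place in the ball where $\chi=1$.

\emph{Step 1: the first equation is conservative.} The operator $\cD$ annihilates functions of $(x,Z)$. Moreover $\cD_iv_j=\delta_{ij}$ and $\cD\zeta=t\mu\,\cD p$. The bracket in \eqref{G} is a function of $(t,x,Z)$. Using $\dv_x(J\cE)=0$ twice, we find
\[
\dv_XU=\dv_x(J\cE)-\cD\cdot(JG)=\mu\,(J\partial_Z\cE)\cdot\cD p .
\]
Hence $\dv_XV=\mu Q$, and $\partial_tn+\dv_X(nV)=0$.

\emph{Step 2: positions.} Consider an integral curve of $V$. In the derivative of $x=Y-\eps JOu$, the two terms containing $G$ cancel, and $\frac d{dt}(-\eps JO)=qO$. Also $\dot W=-\mu p$ and $\dot\theta=0$. Therefore
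\[
\dot x=v,\qquad\dot Z=-\zeta/t,\qquad\dot z=W-t\mu p=w .
\]
By Step 1, it follows that
\[
\partial_t\cM n=-\dv_x\cM(vn)+t^{-1}\partial_Z\cM(\zeta n).
\]
So the bracket in \eqref{G} equals $\partial_t\cE-\cE/t$. Along the curve, this gives $\frac d{dt}(\cE/t)=G/t$.

\emph{Step 3: velocities.} We have $\frac d{dt}(qOu)=\eps^{-1}qJ(qOu)-\kappa t^{-1}JG$. By Step 2,
\[
\dot v=\frac q\eps J\Big(v-\frac\kappa tJ\cE\Big)=\frac q\eps Jv+q\delta\,\frac{\cE}{t}.
\]
Since $w=W-y/t$ and $\dot W=-y/t^2$, equation \eqref{yeq} gives $\dot w=-\dot y/t=q\delta\,t^{-1}L_t\cM n$.

Thus \eqref{dictionary} sends the integral curves of $V$ to the characteristics of \eqref{vlasov}, for the smooth field generated by $\cM n$ through \eqref{fields}. The image of $n\,dX$ is therefore $f^{in}$ transported by a smooth, volume preserving flow. Its charge density is $\cM n$ by the definition of $\cM$. The argument is local in time, which gives the last assertion.
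\end{proof}

Smooth compactly supported solutions of \eqref{vlasov}--\eqref{data} are unique, and so are those of \eqref{gc}. This follows from an $L^2$ estimate on the difference of two solutions, because $\nabla\Delta^{-1}$ maps $L^2$ functions with fixed compact support continuously into $L^2$.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{proofs}

\subsection{A Tame Energy Inequality}

Given a radius $\lambda\in[0,1]$, we set on $\R^6$
\[
A_r(\Xi):=\vl\Xi^r\exp\big(\lambda\vl\Xi^\sigma\big),\qquad\|g\|_r:=\|A_r\hat g\|_{L^2}.
\]
The associated scalar product is $(\cdot,\cdot)_r$. Squared norms are summed over the species. Sobolev norms are always written $\|\cdot\|_{H^r}$. Since $e^{\tau}\le3+\tau e^\tau$ for $\tau\ge0$, we have
\begin{equation}\label{interp}
\|g\|_5\le3\|g\|_{H^5}+\lambda\|g\|_6 .
\end{equation}
The next two lemmas are proved in the Appendix. Their constants are independent of $\lambda$, $\eps$ and $t$.

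\begin{lemma}\label{lift}
If $T$ has order $\beta$ and size $C_T$, then $\|(T\cM g)^\sharp\|_r\le C(\chi,r,\beta)\,C_T\,\|g\|_{r+\beta}$ for $r\ge0$.
\end{lemma}

\begin{lemma}\label{commutator}
For $r\ge0$, we have $\|gg'\|_r\lesssim\|g\|_r\|g'\|_4+\|g\|_4\|g'\|_r$. For $r\ge1$, $0\le\nu\le\frac12$, and real valued $V$ and $g$,
\begin{equation}\label{comm}
|(V\cdot\nabla g,g)_r|\lesssim\|V\|_5\big(\|g\|_r^2+\lambda\|g\|_{r+\sigma/2}^2\big)+\|g\|_5\,\|V\|_{r-\nu}\,\|g\|_{r+\nu}.
\end{equation}
\end{lemma}

We measure the solution by
\[
N^2:=\|n\|_6^2+\|p\|_{7-\sigma}^2,\qquad N_+^2:=\|n\|_{6+\sigma/2}^2+\|p\|_{7-\sigma/2}^2,\qquad N_\flat:=\|n\|_5+\|p\|_5 .
\]
Let $\Pi_l$ be the Fourier projector onto $\{|\Xi|\le l\}$. The \emph{Galerkin system} is obtained by applying $\Pi_l$ to all the terms of \eqref{sheet} and to the data. It is an ordinary differential equation on the range of $\Pi_l$, and its solution exists as long as $N$ stays bounded.

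\begin{proposition}\label{energy}
There is an increasing function $P\ge1$, which depends on $\chi$ but not on $l$, $\eps$ or $\delta$, with the following property. For every $C^1$ function $\lambda(t)\in[0,1]$, the Galerkin solutions satisfy
\begin{equation}\label{energyineq}
\frac12\frac d{dt}N^2\le\Big[\dot\lambda+P(N_\flat)\Big(\mu+\frac\kappa t\big(\lambda+\|p\|_5\big)\Big)\Big]N_+^2+\frac\kappa t\,P(N_\flat)\,N^2 .
\end{equation}
\end{proposition}

\begin{proof}
The function $P=P(N_\flat)$ may grow from line to line. The derivative of the weight produces the term $\dot\lambda N_+^2$. The projector disappears in the scalar products. The term $(\frac32-\sigma)p/t$ has a favorable sign.

By \eqref{vzeta}--\eqref{V}, the field $U$ is built from $n$, $p$, $\chi u$ and $\chi\theta$ by products and by operations $(T\cM\,\cdot)^\sharp$, with $T$ as in Lemma \ref{symbols}(a). Every term contains $n$. The coefficients are bounded, because $\kappa\le1$ and $t\mu\le1$. Lemmas \ref{lift} and \ref{commutator} therefore give, for $4\le r\le7$,
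\begin{equation}\label{Vbound}
\|V\|_r\le\Big(\frac\kappa t+\mu\Big)P\,\big(\|n\|_r+\|p\|_r\big).
\end{equation}
In the same way, $\|Q\|_4\le P$ and $\|Q\|_{6-\sigma/2}\le PN_+$.

\emph{The equation for $n$.} We use \eqref{comm} with $r=6$ and $\nu=0$, and then the product estimate:
\begin{align*}
|(V\cdot\nabla n,n)_6|&\le\Big(\frac\kappa t+\mu\Big)P\,\big(N^2+\lambda N_+^2\big),\\
\mu\,|(nQ,n)_6|&\le\mu\,\|nQ\|_{6-\sigma/2}\,\|n\|_{6+\sigma/2}\le\mu\,PN_+^2 .
\end{align*}

\emph{The equation for $p$.} We use \eqref{comm} with $r=7-\sigma$ and $\nu=\sigma/2$. Because $\sigma\ge\frac12$, we have $7-\frac32\sigma\le6+\frac12\sigma$. Hence \eqref{Vbound} bounds $\|V\|_{r-\nu}$ by $(\kappa/t+\mu)PN_+$, and
\[
|(V\cdot\nabla p,p)_{7-\sigma}|\le\Big(\frac\kappa t+\mu\Big)P\,\Big(N^2+\big(\lambda+\|p\|_5\big)N_+^2\Big).
\]
For the source term, Lemmas \ref{symbols}(c) and \ref{lift} give
\[
\sqrt\delta\;t^{\sigma-\frac32}\,\|(L_t\cM n)^\sharp\|_{7-3\sigma/2}\lesssim\sqrt\delta\;t^{\sigma-\frac32}\,t^{1-2\sigma}\,\|n\|_{6+\sigma/2}\le\mu N_+ .
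\]
This is paired with $\|p\|_{7-\sigma/2}\le N_+$.

Finally, $N\le N_+$ and $\lambda+\|p\|_5\le P$, so all the terms carrying the factor $\mu$ are bounded by $\mu PN_+^2$.
\end{proof}

We shall pass to the limit $l\to\infty$ in the following way. Suppose that the data at a time $t_0$ are supported in $\supp\chi$. Suppose also that $N\le M$ and $\lambda\ge\lambda_*>0$ on intervals $[t_0,\tau_l]$, with $\tau_l\to t_*$. The Galerkin solutions are then the images under $\Pi_l$ of functions supported in $\supp\chi$, which are bounded and Lipschitz in time in every $H^r$. A subsequence therefore converges in every $H^r$, uniformly in time, to a solution of \eqref{sheet} on $[t_0,t_*]$. This solution is supported in $\supp\chi$ and satisfies $N\le M$.

\subsection{The First Stage}

Fix a cutoff $\chi_0$ that equals one on $B_{R_0+1}$. Since $\sigma<1/\gamma$, there is $N_0\ge1$ such that $\|n(1)\|_6\le N_0$ with radius $\lambda=1$, for all $\eps$ and $\delta$.

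\begin{lemma}\label{stage1}
There are $c_0,\delta_0>0$ such that the following holds for $\delta\le\delta_0$ and $\eps\le1$. The system \eqref{sheet} with $\chi=\chi_0$ has a solution on $[1,t_1]$, where
\[
t_1:=\exp(c_0/\kappa).
\]
It satisfies $N\le2N_0$ with radius $\frac12$, and $\supp n(t)\subset B_{R_0+1}$.
\end{lemma}

\begin{proof}
Let $P_0:=P(4N_0)$, and define $\lambda$ by
\[
\lambda(1)=1,\qquad\dot\lambda=-P_0(1+2N_0)(\mu+\kappa/t).
\]
The number
\[
I:=\int_1^{t_1}\Big(\mu+\frac\kappa t\Big)dt\le\frac{\sqrt{\delta_0}}{\sigma-1/2}+c_0
\]
can be made as small as we like, so we may assume $\lambda\ge\frac12$. As long as $N\le2N_0$, the bracket in \eqref{energyineq} is nonpositive. Hence $N\le N_0e^{P_0c_0}<2N_0$, and the Galerkin solutions exist up to $t_1$ with this bound. We pass to the limit. By \eqref{Vbound}, the support of $n$ moves by $\cO(I)$, which is less than one.
\end{proof}

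\subsection{Approximation by the Euler Equation}

We use the classical global regularity of the Euler equation in the plane \cite[Chapters 3 and 4]{MB}, in the following form. Consider data in a bounded subset of $C_c^\infty(\R^3)$. Then \eqref{euler} has a unique solution for $s\in\R$, and this solution stays in a bounded subset of $C_c^\infty(\R^3)$ on compact time intervals. The parameter $w$ is harmless, since the derivatives of $\omega$ with respect to $w$ satisfy linear equations with smooth coefficients.

We introduce the guiding center moments, which are functions of $(t,Y,W)$:
\[
\varrho_a:=\int n_a\,du\,d\theta,\qquad m_a:=\int u\,n_a\,du\,d\theta,\qquad\varpi:=\sum_ae_a\varrho_a .
\]
We \emph{define} $\omega$ as the solution of \eqref{euler} such that $\omega(c_0)=\varpi(t_1)$. By Lemma \ref{stage1}, its bounds on $0\le s\le S$ depend only on $S$ and on the data.

From now on $S\ge c_0$. We consider families of solutions on $[1,t_*]$, with $t_1\le t_*\le e^{S/\kappa}$, which we call \emph{admissible}. They coincide with the solution of Lemma \ref{stage1} on $[1,t_1]$. On $[t_1,t_*]$ they solve \eqref{sheet} with another cutoff $\chi_1$, which equals one on $\supp\chi_0$. They are bounded in every $H^r$, uniformly in $\eps$, $\delta$ and $t$.

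In the rest of this subsection, $\cO(\cdot)$ refers to every $H^r$ norm on a fixed ball. The implied constants may depend on $S$, on $\chi_1$ and on these bounds.

\begin{proposition}\label{low}
There are $R_1$ and $M_0$, \emph{depending only on $S$ and the data}, with the following property. Consider an admissible family such that $\chi_1=1$ on $B_{R_1+1}$. For $\eps$ small enough and $1\le t\le t_*$,
\begin{gather}
y=\cO\big(\delta\log^2(2t)\big),\qquad\supp n(t)\subset B_{R_1},\qquad\|n(t)\|_{H^5}\le M_0,\label{lowbounds}\\
\varpi(t)-\omega(\kappa\log t)=\cO\big(\eps+\delta h(t)\big).\label{compare}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: the longitudinal motion.} We have $V=\cO(\kappa/t+\mu)$, whose time integral is bounded. By Lemma \ref{symbols}(c), the source in \eqref{yeq} is $\cO(\delta\log(2t)/t)$. Since $y(1)=0$, the Sobolev estimate for transport equations gives the first bound in \eqref{lowbounds}. It follows that
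\begin{equation}\label{longsmall}
\mu p=\cO(\delta h/t),\qquad\mu Q=\cO(\delta h/t),\qquad\zeta=\cO(h).
\end{equation}
In Steps 2 to 4, we work up to the last time $t_{**}\le t_*$ until which $\supp n\subset B_{R_1+1}$. We will choose $R_1\ge R_0+1$, so that $t_{**}\ge t_1$. The current cutoff then equals one on the support of $n$.

\emph{Step 2: the reduced equations.} We expand the shifts $\eps JOu$ and $\theta/t$ by Taylor's formula:
\[
\cM n=\varpi+\cO(\eps+1/t),\qquad\cM(vn)=j+\cO(\eps+1/t),\qquad j:=\sum_ae_aq_aO_am_a .
\]
We combine this with Lemma \ref{symbols} and \eqref{longsmall}. Where the cutoff equals one,
\[
\cE^\sharp=K\varpi+\cO(\eps+h),\qquad G=-K\dv j+(qOu\cdot\nabla)K\varpi+\cO(\eps+h),
\]
the right-hand sides being evaluated at $(Y,W)$. Define
\[
\mathbf v:=JK\varpi,\qquad\mathbf B_au:=-O_a^{-1}J(O_au\cdot\nabla)K\varpi,\qquad\mathbf c_a:=q_a^{-1}O_a^{-1}JK\dv j .
\]
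Then $\dv\mathbf v=0$ and $\operatorname{tr}\mathbf B_a=0$. Since $\kappa\le\delta$, we obtain
\begin{equation}\label{reduced}
\partial_tn_a+\frac\kappa t\Big(\mathbf v\cdot\nabla_Yn_a+(\mathbf B_au+\mathbf c_a)\cdot\nabla_un_a\Big)=\cO\Big(\frac{\eps\kappa+\delta h}{t}\Big).
\end{equation}
We integrate this equation against $1$ and against $u$, with respect to $(u,\theta)$:
\begin{align}
\partial_t\varrho_a+\frac\kappa t\,\mathbf v\cdot\nabla\varrho_a&=\cO\Big(\frac{\eps\kappa+\delta h}{t}\Big),\label{rhoeq}\\
\partial_tm_a+\frac\kappa t\Big(\mathbf v\cdot\nabla m_a-\mathbf B_am_a-\mathbf c_a\varrho_a\Big)&=\cO\Big(\frac{\eps\kappa+\delta h}{t}\Big).\label{meq}
\end{align}

\emph{Step 3: comparison with $\omega$.} By \eqref{rhoeq}, the difference $d:=\varpi(t)-\omega(\kappa\log t)$ satisfies
\[
\partial_td+\frac\kappa t\Big(\mathbf v\cdot\nabla d+(JKd)\cdot\nabla\omega\Big)=\cO\Big(\frac{\eps\kappa+\delta h}{t}\Big),\qquad d(t_1)=0 .
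\]
Both $d$ and $\omega$ are supported in a fixed ball, so $\|(JKd)\cdot\nabla\omega\|_{H^r}\lesssim\|d\|_{H^r}$. We apply Gr\"onwall's lemma from $t_1$, in both time directions. We have
\[
\int_1^{t_*}\frac\kappa\tau\,d\tau\le S,\qquad\int_t^\infty\frac{h(\tau)}{\tau}\,d\tau\lesssim h(t),\qquad h(t_1)\lesssim\kappa^2 .
\]
This gives \eqref{compare}.

\emph{Step 4: bounds that do not depend on $\chi_1$.} For $t\le t_1$, they are given by Lemma \ref{stage1}. For $t\ge t_1$, we use the variable $s=\kappa\log t\in[c_0,S]$. Here $h(t)\lesssim\kappa^2$, so in this variable the errors in \eqref{reduced}--\eqref{meq} are $\cO(\eps)$. By Step 3, we may replace $\varpi$ by $\omega$ in $\mathbf v$ and $\mathbf B_a$ at the same cost. We take $\eps$ so small that all these errors are at most one in the finitely many norms used below.

The three equations now form a triangular \emph{linear} system, whose coefficients and data are controlled by $S$ and Lemma \ref{stage1} alone.

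First, \eqref{rhoeq} bounds $\varrho_a$ in $H^{10}$. Next, the multiplier $K\dv$ is bounded on $H^{10}(\R^3)$, and the $O_a$ are rotations that do not depend on $(Y,W)$. Hence \eqref{meq} bounds $m_a$, and therefore $\mathbf c_a$, in $H^{10}$.

It follows that the integral curves of $V$ issued from $\supp n(t_1)$ satisfy $|dX/ds|\le C_S(1+|X|)$, where $C_S$ depends only on $S$ and the data. They remain in a ball $B_{R_1}$ determined by $C_S$ and $R_0$. Finally, the $H^5$ estimate for the transport equation \eqref{reduced} on this ball gives $M_0$.

The support of $n$ moves continuously and stays in $B_{R_1}$. Hence $t_{**}=t_*$.
\end{proof}

\subsection{Uniform Lower Bound on the Time of Existence}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $R_1$ and $M_0$ from Proposition \ref{low}. Choose $\chi_1$ equal to one on $B_{R_1+1}\cup\supp\chi_0$, and let $P$ be the function of Proposition \ref{energy} for this cutoff. We define, in this order,
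\[
P_1:=P(6M_0+5),\qquad M_1:=2N_0e^{P_1S},\qquad\lambda(t):=\frac{t^{-\kappa P_1(5+M_1)}}{M_1},\qquad\lambda_*:=\frac{e^{-SP_1(5+M_1)}}{M_1}.
\]
On $[t_1,e^{S/\kappa}]$, we have $\lambda_*\le\lambda\le1/M_1\le\frac12$. Recall that $t_1=e^{c_0/\kappa}$ and $\kappa\le\eps$. For $\eps$ small, we therefore have on this interval
\begin{equation}\label{musmall}
\mu\le\frac\kappa t\,\lambda_* .
\end{equation}
Step 1 of Proposition \ref{low} shows that, for an admissible family and $t\ge t_1$,
\begin{equation}\label{psmall}
\|p(t)\|_{H^5}\lesssim t^{\sigma-\frac32}\log^2(2t),\qquad\text{hence}\qquad\|p(t)\|_{H^5}<\lambda_*\quad\text{for $\eps$ small.}
\end{equation}
In particular, this holds at $t=t_1$.

We solve the Galerkin system with the cutoff $\chi_1$, starting from the state at time $t_1$ given by Lemma \ref{stage1}. Let $\tau_l$ be the first time at which
\begin{equation}\label{stop}
\|n\|_{H^5}=2M_0\qquad\text{or}\qquad\|p\|_{H^5}=\lambda_*,
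\end{equation}
or let $\tau_l=e^{S/\kappa}$ if this does not happen earlier. On $[t_1,\tau_l]$, and as long as $N\le M_1$, inequality \eqref{interp} gives
\[
N_\flat\le6M_0+5,\qquad\|p\|_5\le(3+M_1)\lambda .
\]
Together with \eqref{musmall}, this shows that the bracket in \eqref{energyineq} is at most
\[
\dot\lambda+\frac\kappa t\,P_1(5+M_1)\,\lambda=0 .
\]
Hence $N\le2N_0e^{P_1(S-c_0)}<M_1$. By continuity, the bound $N\le M_1$ holds on all of $[t_1,\tau_l]$.

We extract a subsequence with $\tau_l\to t_*$ and pass to the limit. The resulting solutions form an admissible family, whose bounds depend only on $M_1$ and $\lambda_*$. These constants were fixed in terms of $S$ and the data. Proposition \ref{low} and \eqref{psmall} therefore apply for $\eps\le\eps_0(S)$. They give
\[
\|n(t_*)\|_{H^5}\le M_0,\qquad\|p(t_*)\|_{H^5}<\lambda_* .
\]
The convergence holds in $H^5$, uniformly in time. So \eqref{stop} cannot occur for large $l$, and $t_*=e^{S/\kappa}$.

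Since $\supp n\subset B_{R_1}$, Proposition \ref{equivalence} provides the solution of the MVP system. The inclusion \eqref{support} follows from \eqref{dictionary}. The function $\varrho=\cM n$ stays in a bounded subset of $C_c^\infty(\R^3)$, and $t\partial_z=\partial_Z$. Thus \eqref{decay} follows from \eqref{fields} and Lemma \ref{symbols}. When $S\le c_0$, only Lemma \ref{stage1} is needed, and it holds for all $\eps\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We have $\varrho=\varpi+\cO(\eps+1/t)$, so \eqref{mainapprox} follows from \eqref{compare}. By \eqref{nin}, we have $\varpi(1)=\omega^{in}+\cO(\eps)$. Then \eqref{compare} at $t=1$ gives \eqref{omega0}.

Now fix $\delta$ and a time $T$. On $[1,T]$, the functions $(n,p)$ are bounded and Lipschitz in time in every $H^r$, uniformly in $\eps$. Consider any limit point as $\eps\to0$. In the limit $\kappa U=0$, so the position $x=Y$ is constant along the trajectories. The pair $(z,w)$ still obeys the equations found in Proposition \ref{equivalence}. The image of $n\,dX$ in the variables $(x,z,w)$ therefore solves \eqref{gc}. By uniqueness, the whole family $\varrho(T)$ converges to $\varrho^0(T):=T\rho^0(T,x,Tw)$.

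Since $\kappa\log T\to0$, estimate \eqref{mainapprox} gives
\[
\limsup_{\eps\to0}\ \|\omega^{\eps,\delta}(0)-\varrho^0(T)\|_{H^r}\lesssim h(T).
\]
It follows that $\omega^{\eps,\delta}(0)$, as $\eps\to0$, and $\varrho^0(T)$, as $T\to\infty$, are both Cauchy and have the same limit.
\end{proof}

\subsection{The Confinement Time}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) On $[1,t_1]$, we have $x=Y+\cO(\eps)$ and $\dot Y=\cO(\kappa/t)$. The transverse displacement of a particle is therefore $\cO(\eps+\kappa\log t)$. This proves (i).

(ii) By Theorem \ref{thm2}, $\omega^{\eps,\delta}(0)$ converges to a function $\omega_0$. This function is $\omega^{in}$ when $\delta=\eps$, and it is the profile of \eqref{gc} when $\delta$ is fixed. The system \eqref{gc} preserves the mirror symmetry and the transverse supports. In both cases, $\omega_0$ is thus odd in $x_2$, and it is nonnegative with positive integral on $\{x_2>0\}$.

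Let $\bar\omega$ be the solution of \eqref{euler} issued from $\omega_0$. We fix a value of $w$ for which $\omega_0(\cdot,w)\not\equiv0$, and we use a classical computation for vortex pairs (see \cite{ISG}). Below, all integrals are taken over $\{x_2>0\}$. This half plane is invariant under the flow. The positive numbers $I_0:=\int\bar\omega\,dx$ and $I_1:=\int x_2\bar\omega\,dx$ are conserved. With $\bar x'=(x_1',-x_2')$, the Biot--Savart law gives
\[
\frac d{ds}\int x_1\bar\omega\,dx=-\frac1{2\pi}\iint\frac{x_2+x_2'}{|x-\bar x'|^2}\,\bar\omega(x)\,\bar\omega(x')\,dx\,dx' .
\]
While $\bar\omega$ is supported in $\{|x|\le R\}$, the right-hand side is at most $-I_0I_1/(4\pi R^2)$. On the other hand, $|\int x_1\bar\omega\,dx|\le RI_0$. Hence there is a time $S>0$ at which $\bar\omega(S)$ is nonzero at some point with $|x|>R$.

The estimate used in Step 3 of Proposition \ref{low} shows that $\omega^{\eps,\delta}(S)\to\bar\omega(S)$. By \eqref{mainapprox}, for small $\eps$ the density $\rho$ at time $e^{S/\kappa}$ is nonzero at a point with $|x|>R$. This means that $T_R\le e^{S/\kappa}$.
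\end{proof}

\section{Appendix: Fourier Estimates}

We repeatedly use the inequality
\begin{equation}\label{peetre}
A_r(\Xi)\lesssim A_r(\Xi')\,A_r(\Xi-\Xi'),\qquad r\ge0 .
\end{equation}

\subsection{Proof of Lemma \ref{lift}}

Let
\[
\Xi_a(k,\xi):=\big(k,\,-\eps(JO_a)^{\mathsf T}k,\,\xi,\,\xi/t\big)\in\R^6 .
\]
Then, up to normalizing constants,
\[
\widehat{\cM g}(k,\xi)=\sum_ae_a\,(\hat\chi*\hat g_a)\big(\Xi_a(k,\xi)\big),\qquad
\widehat{\varphi_a^\sharp}(\Xi)=\int\hat\chi\big(\Xi-\Xi_a(k,\xi)\big)\,\hat\varphi(k,\xi)\,dk\,d\xi .
\]
The key fact is that
\[
|\Xi_a(k,\xi)|^2=(1+\eps^2)|k|^2+(1+t^{-2})\xi^2
\]
depends neither on the species nor on the gyration phase. We may thus write $\tilde A_r(k,\xi):=A_r(\Xi_a(k,\xi))$, with no index $a$. Moreover $\vl{\Xi_a(k,\xi)}$ is comparable to $\vl{k,\xi}$.

Define the positive operators
\[
(\mathcal T_aH)(k,\xi):=\int\vl{\Xi_a(k,\xi)-\Xi}^{-7}H(\Xi)\,d\Xi .
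\]
Let $k'$ and $\xi'$ be the components of $\Xi$ dual to $Y$ and $W$. By the Cauchy--Schwarz inequality,
\[
|\mathcal T_aH(k,\xi)|^2\lesssim\int\vl{k-k',\xi-\xi'}^{-7}\,|H(\Xi)|^2\,d\Xi .
\]
Hence $\mathcal T_a$ is bounded from $L^2$ to both $L^2_{k,\xi}$ and $L^2_\xi L^\infty_k$. By duality, $\mathcal T_a^*$ is bounded from both $L^2_{k,\xi}$ and $L^2_\xi L^1_k$ to $L^2$.

Because $\chi\in G^\gamma$ and $\sigma<1/\gamma$, we have $A_r|\hat\chi|\lesssim\vl\Xi^{-7}$ for every $r$. So \eqref{peetre} gives
\[
\tilde A_{r+\beta}\,|\widehat{\cM g}|\lesssim\sum_a\mathcal T_a\big(A_{r+\beta}|\hat g_a|\big),\qquad
A_r\,|\widehat{\varphi_a^\sharp}|\lesssim\mathcal T_a^*\big(\tilde A_r|\hat\varphi|\big).
\]
Take $\varphi=T\cM g$. By the first inequality, the part of $\tilde A_r|\hat\varphi|$ where $|k|\ge1$ is bounded in $L^2_{k,\xi}$ by a multiple of $C_T\|g\|_{r+\beta}$. The part where $|k|\le1$ obeys the same bound in $L^2_\xi L^1_k$. The second inequality concludes the proof. \qed

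\subsection{Proof of Lemma \ref{commutator}}

These estimates are variants of those in \cite{LO,KV,BMM}. The product estimate follows from
\[
A_r(\Xi_1+\Xi_2)\lesssim A_r(\Xi_1)A_0(\Xi_2)+A_0(\Xi_1)A_r(\Xi_2),
\]
from Young's inequality, and from the bound $\|A_i\hat g\|_{L^1}\lesssim\|g\|_r$, which is valid on $\R^6$ for $r>i+3$.

For \eqref{comm}, we commute $A_r(D)$ with $V\cdot\nabla$. After an integration by parts, the term in which $V\cdot\nabla$ acts on $A_r(D)g$ is bounded by
\[
\|\dv V\|_{L^\infty}\|g\|_r^2\lesssim\|V\|_5\|g\|_r^2 .
\]
With $\Xi=\Xi_1+\Xi_2$, the commutator contributes at most a multiple of
\[
\iint|A_r(\Xi)-A_r(\Xi_2)|\;|\Xi_2|\;|\hat V(\Xi_1)|\;|\hat g(\Xi_2)|\;A_r(\Xi)|\hat g(\Xi)|\;d\Xi_1\,d\Xi_2 .
\]

Suppose first that $|\Xi_1|\le\vl{\Xi_2}/2$. Then $\vl\cdot$ is comparable to $\vl{\Xi_2}$ on the segment from $\Xi_2$ to $\Xi$. We have $|\nabla A_r|\lesssim\vl\cdot^{-1}(1+\lambda\vl\cdot^\sigma)A_r$, so the mean value theorem gives
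\[
|A_r(\Xi)-A_r(\Xi_2)|\,|\Xi_2|\lesssim A_1(\Xi_1)\,\Big(1+\lambda\vl\Xi^{\sigma/2}\vl{\Xi_2}^{\sigma/2}\Big)\,A_r(\Xi_2).
\]
By Young's inequality, this region gives the first term of \eqref{comm}.

In the remaining region, $\vl\Xi+\vl{\Xi_2}\lesssim\vl{\Xi_1}\lesssim\vl\Xi\vl{\Xi_2}$. Therefore
\[
\big(A_r(\Xi)+A_r(\Xi_2)\big)|\Xi_2|\lesssim A_r(\Xi_1)A_1(\Xi_2)\lesssim\vl\Xi^\nu\,A_{r-\nu}(\Xi_1)\,A_{1+\nu}(\Xi_2).
\]
Since $\|A_{1+\nu}\hat g\|_{L^1}\lesssim\|g\|_5$, this region gives the last term of \eqref{comm}. \qed

\end{document}
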